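\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The $\db$-equation and zero varieties in pseudoconvex domains]{An $L^1$ estimate for the $\db$-equation in the K\"ahler--Einstein metric and application to the zero varieties of the Nevanlinna classes of general pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Holomorphic functions with prescribed zeros and optimal growth have been constructed in several families of domains whose boundary geometry is known explicitly. We show that pseudoconvexity alone gives such functions, up to a logarithmic factor whose exponent does not depend on the dimension. For example, in any bounded pseudoconvex domain with Lipschitz boundary, a principal divisor $X$ with $\int_X\delta|\log\delta|^{a}<\infty$ for some $a>3$ is defined by a function of the Nevanlinna class.

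The main step is an anisotropic $L^1$ estimate for the $\db$-equation, in which the data are measured in the K\"ahler--Einstein metric. It holds in every bounded pseudoconvex domain of $\C^n$, with a constant depending only on $n$.
\end{abstract}

\keywords{pseudoconvex domain, $\db$-equation, K\"ahler--Einstein metric, Nevanlinna class}
\subjclass[2020]{32A60, 32W05, 32Q20}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded domain in $\C^n$ and let $\delta$ be the distance to its boundary. A holomorphic function $F\not\equiv0$ belongs to the Nevanlinna class $N_0(\Omega)$ if
\[
T_F(\eps)=\frac1\eps\int_{\{\eps<\delta<2\eps\}}\bigl|\log|F|\bigr|\,dV
\]
is bounded. It belongs to the Nevanlinna--Djrbachian class $N_\alpha(\Omega)$, $\alpha>0$, if $\delta^{\alpha-1}\log|F|$ is integrable. For a $\mathcal C^2$ boundary these are the usual classes, and the divisor $X$ of a function of $N_\alpha(\Omega)$ satisfies
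\begin{equation}\label{bl}
\int_X\delta^{1+\alpha}<\infty ,
\end{equation}
area being counted with multiplicities. The case $\alpha=0$ is the Blaschke condition.

Call a divisor \emph{principal} if some holomorphic function defines it. In a pseudoconvex domain with $H^2(\Omega,\mathbb Z)=0$ this is automatic. For principal divisors in strictly pseudoconvex domains, \eqref{bl} is also sufficient, by the theorems of G. M. Henkin and H. Skoda (\cite{Hen,Sko}) and of Sh. A. Dautov and Henkin (\cite{DH}). The Henkin--Skoda theorem was extended to several families of finite type, and in particular to lineally convex domains by Ph. Charpentier, Y. Dupain and M. Mounkaila (\cite{CDM}). Our main result assumes neither convexity nor finite type.

\begin{thm}\label{main}
Let $\Omega$ be a bounded pseudoconvex domain in $\C^n$ with Lipschitz boundary, and let $X$ be a principal divisor in $\Omega$.
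\begin{enumerate}
\item If $\int_X\delta|\log\delta|^a<\infty$ for some $a>3$, then $X$ is defined by a function $F\in N_0(\Omega)$, which may be chosen with $\log|F|\in W^{1,1}(\Omega)$.
\item If $X$ satisfies the Blaschke condition, it is defined by a function $F$ with $T_F(\eps)=O(|\log\eps|^3)$. In particular $F\in N_\alpha(\Omega)$ for all $\alpha>0$.
\item If $\alpha>0$ and $\int_X\delta^{1+\alpha}|\log\delta|^2<\infty$, then $X$ is defined by a function of $N_\alpha(\Omega)$.
\end{enumerate}
\end{thm}

Thus every principal divisor of finite area is defined by a Nevanlinna function. Moreover, for a $\mathcal C^2$ boundary, the infimum of the $\alpha>0$ satisfying \eqref{bl} equals the infimum of those for which $X$ is defined in $N_\alpha(\Omega)$. To our knowledge both statements are new even for smooth domains of finite type in $\C^3$. We do not claim that the powers of the logarithm are optimal. Section \ref{rem} shows that some power is necessary in the underlying result on positive currents.

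The proof has three steps. We solve the $\db$-equation with an anisotropic $L^1$ estimate, we prove a Malliavin condition for closed positive currents, and we combine the two to solve the $\partial\db$-equation. The extremal bases of the finite type theory are replaced by the complete K\"ahler--Einstein metric. The first step is the essential one, and it needs no boundary regularity.

\begin{thm}\label{dbar}
Let $D$ be a bounded pseudoconvex domain in $\C^n$, and let $g$ be its complete K\"ahler--Einstein metric, with $\mathrm{Ric}(g)=-g$. For every $\db$-closed $(0,1)$-form $f$ with $|f|_g\in L^1(D)$, the equation $\db u=f$ has a solution such that
\[
\int_D|u|\,dV\le C_n\int_D|f|_g\,dV ,
\]
where $C_n$ depends only on $n$.
\end{thm}

\section{Solutions of the $\db$-equation with estimates in the K\"ahler--Einstein metric}

In this Section $D$ is a bounded pseudoconvex domain, and $\varphi\ge0$ is smooth and plurisubharmonic (psh) in $D$. Lemma \ref{KE} provides a smooth solution, bounded from below, of
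\begin{equation}\label{MA}
\det(\Phi_{j\bar k})=e^{\Phi-\varphi}
\end{equation}
such that $g=(\Phi_{j\bar k})$ is a complete K\"ahler metric. We prove the following weighted form of Theorem \ref{dbar}.

\begin{thm}\label{wdbar}
If $f$ is a $\db$-closed $(0,1)$-form and $|f|_ge^{-\varphi}\in L^1(D)$, then $\db u=f$ has a solution with
\[
\int_D|u|e^{-\varphi}dV\le C_n\int_D|f|_g\,e^{-\varphi}dV .
\]
\end{thm}

Here $|f|_g$ plays the role of the quantity $\delta\|f\|_k$ of \cite{CDM}. After \cite{Hen,Sko}, $L^1$ estimates suited to the study of zero sets were obtained for complex ellipsoids (\cite{BC}), for finite type in $\C^2$ (\cite{CNS}), for convex and lineally convex domains of finite type (\cite{BCD,Cum,DM,CDM}), and for some convex domains of infinite type in $\C^2$ (\cite{KR}). These proofs rely on pointwise bounds for kernels. The integral operators constructed by P. Bonneau and K. Diederich for general smooth pseudoconvex domains (\cite{BoD}) give estimates with a loss. In the sup norm, Y.-H. Du recently showed that estimates can fail even for finite type (\cite{Du}).

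We use no kernel. The heat flow first replaces $f$ by a form that is controlled on each unit ball of $g$. We then construct a logarithmically psh majorant of this form with a comparable integral, and we use it as a weight in H\"ormander's estimate. The difficulty is the integral of the majorant. Geometry gives peak functions $e^\theta$ for which a large power $e^{\beta\theta}$ is integrable, whereas we need $\beta=1$. A concavity property in $\beta$ (Lemma \ref{mono}) closes this gap.

\subsection{Geometry of the metric}

By \eqref{MA}, $\mathrm{Ric}(g)=-g+(\varphi_{j\bar k})\ge-g$. We use the Riemannian metric $4\sum g_{j\bar k}dz_jd\bar z_k$. Its Laplacian is $\Delta=\sum g^{j\bar k}\partial_j\db_k$, and $|\nabla\chi|=|\db\chi|_g$ for real $\chi$. Write $d$ for its distance and $B(x,r)$ for its balls, and put
\[
d\nu=e^{\Phi-\varphi}dV,\qquad V_x=\nu(B(x,1)),\qquad P_t=e^{t\Delta}.
\]
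The measure $\nu$ is a constant multiple of the Riemannian volume, and $\fint$ denotes a mean with respect to $\nu$. In this Section $C$ and $c$ depend only on $n$ unless otherwise stated.

We will use the following standard consequences of completeness and of the Ricci bound. Here $B$ is a ball of radius $r\le1$, and $a\ge0$.
\begin{enumerate}
\item[(R1)] $\nu(2B)\le C\nu(B)$, and $\nu(B(x,R))\le Ce^{\kappa R}V_x$ for all $R$, with $\kappa=\kappa(n)$ (Bishop--Gromov).
\item[(R2)] If $\Delta a\ge-Aa$ in $2B$ and $q>0$, then $\sup_Ba^q\le C(n,A,q)\fint_{2B}a^q$. If $\partial_ta\le\Delta a$ and $t\le1$, then $a(x,t)$ is at most $C$ times the mean of $a$ over $B(x,\sqrt t)\times(t/2,t)$ (\cite{Sal}).
\item[(R3)] If $\Delta a\le0$ in $4B$, then $\fint_Ba\le C\inf_Ba$ (\cite{Sal}).
\item[(R4)] There is $\chi\ge0$, supported in $2B$ and equal to $1$ on $B$, with $|\Delta\chi|\le Cr^{-2}$ (\cite[Theorem 6.33]{CC}).
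\item[(R5)] If $a$ is harmonic in $B(x,1)$, then $|\nabla a|(x)\le Ca(x)$ (\cite{CY75}). If $d(x,y)\le2$, then $P_1a(y)\le CP_2a(x)$ for $a\in L^1(\nu)$ (\cite{LY}).
\end{enumerate}
H\"ormander's estimate will be used in the following form (\cite{Dem}). If $\Psi-b\Phi$ is psh for some $b>0$ and $\db f=0$, then $\db u=f$ has a solution with
\begin{equation}\label{H}
\int_D|u|^2e^{-\Psi}dV\le\frac1b\int_D|f|_g^2\,e^{-\Psi}dV,
\end{equation}
provided the right side is finite.

\begin{lem}\label{KE}
Equation \eqref{MA} has a smooth solution, bounded from below, for which $g$ is complete and:
\begin{enumerate}
\item $\Phi(z)\le\sup\{\varphi(\zeta):|\zeta-z|\le\delta(z)/2\}-2n\log\delta(z)+C$;
\item $\Lambda=1+\Phi-\inf\Phi$ satisfies $|\nabla\Lambda|\le C\Lambda$;
\item if $\varphi-t|z|^2$ is psh, $t>0$, then $|f|_g^2\le(n/t)|f|^2$ for every $(0,1)$-form $f$, where $|f|$ is the Euclidean norm.
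\end{enumerate}
\end{lem}

\begin{proof}
We follow \cite{MY}. Exhaust $D$ by smooth strictly pseudoconvex domains $D_j\Subset D$. By \cite{CY80}, \eqref{MA} has a solution $\Phi_j$ in $D_j$ which tends to $+\infty$ at the boundary and defines a complete metric $g_j$. By the maximum principle, the $\Phi_j$ decrease. Comparison with the explicit solutions in balls shows that they are uniformly bounded from below and that their limit $\Phi$ satisfies (1). Also, $\Phi$ is at least the solution corresponding to $\varphi=0$, which tends to $+\infty$ at $\partial D$ (\cite{MY}).

Yau's Schwarz lemma (\cite{Yau}), applied to the inclusion of $D_j$ in a large ball, bounds $g_j$ from below by a fixed multiple of the Euclidean metric. Then \eqref{MA} bounds $g_j$ locally from above, and the interior estimates for the complex Monge--Amp\`ere equation give smooth local convergence.

The function $1+\Phi_j-\inf\Phi+\frac n2(1-y^2)$ is positive and harmonic on the Riemannian product $D_j\times(-1,1)$. The gradient estimate in (R5) gives (2) in the limit. Thus $\log\Lambda$ is a proper Lipschitz function, so $g$ is complete.

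For (3), Bochner's formula shows that $\sigma=\sum_j|dz_j|_g^2$ satisfies $\Delta\sigma\ge-\sigma+t\sigma^2/n$. The Omori--Yau maximum principle (\cite{CY75}) gives $\sigma\le n/t$.
\end{proof}

\subsection{An extremal problem}

Let $\PP$ be the set of functions $\theta\not\equiv-\infty$ such that $\theta+\Phi$ is psh. It is convex, contains the constants, and is stable under $\max$ and under $(\theta,\theta')\mapsto\log(e^\theta+e^{\theta'})$. Its elements satisfy $\Delta\theta\ge-n$, so (R2) applies to $e^{\beta\theta}$ for $\beta>0$.

Fix a probability measure $\lambda$ with finite support $\{x_1,\dots,x_l\}$. For $\beta\ge1$ put
\[
J_\beta(\theta)=\log\int e^{\beta\theta}d\nu-\beta\int\theta\,d\lambda,\qquad G(\beta)=\inf_{\PP}J_\beta .
\]
For $1\le\beta\le k/2$, let $G_k(\beta)$ be the infimum over the functions $\theta=k^{-1}\log|s|-\Phi$ with $s$ holomorphic. For such a function,
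\[
e^{\beta\theta}d\nu=|s|^pe^{-\varphi_\beta}dV,\qquad p=\beta/k\le\tfrac12,\qquad\varphi_\beta=(\beta-1)\Phi+\varphi .
\]
The choice $s=1$ shows that $G_k<\infty$. The submean inequality for $e^{\beta(\theta+\Phi)}$, on small Euclidean balls centered at the $x_j$, gives
\begin{equation}\label{low}
G(\beta)\ge-\eps\beta-A_\eps\qquad(\beta\ge1)
\end{equation}
for every $\eps>0$ and some finite $A_\eps$.

When $\lambda$ is a Dirac mass, $\beta=1$ and $\varphi=0$, this problem defines the supercanonical volume form of H. Tsuji (\cite{Tsu}). The approximation argument in the next Lemma comes from R. Berman and J.-P. Demailly (\cite{BeD}; see \cite{CYa} for domains).

\begin{lem}\label{approx}
The infimum $G_k(\beta)$ is attained and is lower semicontinuous in $\beta$. Moreover $G_k(\beta)\to G(\beta)$ as $k\to\infty$.
\end{lem}

\begin{proof}
Normalize $\int|s|^pe^{-\varphi_\beta}dV=1$. The first two assertions then follow from Montel's theorem and Fatou's lemma.

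Clearly $G_k\ge G$. Let $J_\beta(\theta)<\infty$ with $\int e^{\beta\theta}d\nu=1$, and put $\psi=\beta(\theta+\Phi)$. Apply the Ohsawa--Takegoshi theorem (\cite{OT}) at each $x_j$, and combine the extensions using fixed interpolation polynomials. This gives a holomorphic $s$ with
\[
s(x_j)=e^{\psi(x_j)/p},\qquad\int|s|^2e^{-(2/p-1)\psi-\varphi_\beta}dV\le A,
\]
where $A$ is a multiple of $\sum e^{\psi(x_j)-\varphi_\beta(x_j)}$ and does not depend on $k$. H\"older's inequality for the probability measure $e^{\psi-\varphi_\beta}dV$ gives $\int|s|^pe^{-\varphi_\beta}dV\le A^{p/2}$. Hence $G_k(\beta)\le J_\beta(\theta)+\frac p2\log A$.
\end{proof}

Since $p<1$, the second variation at a minimizer carries information: it turns \eqref{H} into a real Poincar\'e inequality. In \cite{CK} circular symmetry serves a similar purpose.

\begin{lem}\label{ext}
Let $1<\beta\le k/2$, and let $\theta=k^{-1}\log|s|-\Phi$ attain $G_k(\beta)$. Let $\mu$ be the probability measure proportional to $e^{\beta\theta}\nu$, let $\|\cdot\|$ be the norm of $L^2(\mu)$, and put $\mathcal M=\{h\in L^2(\mu):hs\text{ is holomorphic}\}$. Then:
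\begin{enumerate}
\item $\int h\,d\mu=\int h\,d\lambda$ for $h\in\mathcal M$;
\item if $\lambda$ is a Dirac mass, $\|\chi-\int\chi\,d\mu\|^2\le\frac3{\beta-1}\|\nabla\chi\|^2$ for every bounded real Lipschitz function $\chi$;
\item $e^{\eps|\theta|}\in L^1(\mu)$ for some $\eps>0$;
\item there is $h\in\mathcal M$ with $\|\theta-h\|^2\le\dfrac n{\beta(\beta-1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $s(x_j)\ne0$. For $\zeta\in\C$,
\[
|1+\zeta|^p=1+p\re\zeta+\tfrac{p^2}4|\zeta|^2-\tfrac{p(2-p)}4\re\zeta^2+O\bigl(\min(|\zeta|^2,|\zeta|^3)\bigr).
\]
Compare $s$ with $s(1+\tau h)$, where $h\in\mathcal M$ and $\tau\in\C$ is small. The first order terms give (1). If $h$ vanishes at all the $x_j$, the second order terms give
\[
\Bigl|\int h^2d\mu\Bigr|\le\frac p{2-p}\|h\|^2\le\frac13\|h\|^2,
\]
so $\|\re h\|^2\le2\|\im h\|^2$. For such an $h$ and any real $\chi\in L^2(\mu)$ we obtain
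\begin{equation}\label{angle}
\|\chi\|\le\|\chi-\re h\|+\sqrt2\,\|\im h\|\le\sqrt3\,\|\chi-h\| .
\end{equation}
On the other hand, apply \eqref{H} to $\db(\chi s)$ with $\Psi=(2-p)\log|s|+\varphi_\beta$. For bounded real Lipschitz $\chi$ this gives $h\in\mathcal M$ with
\begin{equation}\label{Hmu}
\|\chi-h\|^2\le(\beta-1)^{-1}\|\nabla\chi\|^2 .
\end{equation}
If $\lambda$ is a Dirac mass, $h-\int h\,d\mu$ vanishes at $x_1$ by (1). Applying \eqref{angle} to this function and to $\chi-\int\chi\,d\mu$ proves (2).

In the proof of (3), constants may depend on all the data. Let $\rho=d(x_1,\cdot)$ and $R>\max\rho(x_j)$, and suppose that $\chi=0$ on $\{\rho\le R\}$. Adding $2n\sum\log|z-x_j|$ to $\Psi$ gives \eqref{Hmu} with another constant and with $h(x_j)=0$. So $\|\chi\|\le A\|\nabla\chi\|$ by \eqref{angle}. Take $\chi=\exp(\eps\min((\rho-R)^+,T))-1$ with $\eps A\le1/2$. Then $\|\chi\|\le\frac12\|\chi+1\|$, and letting $T\to\infty$ shows that $e^{2\eps\rho}\in L^1(\mu)$.

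By (R1) and (R2), $e^{\beta\theta(y)}\lesssim V_y^{-1}\lesssim e^{\kappa\rho(y)}$, which controls $\theta^+$. By (R1), $e^{-\beta\theta-(\kappa+1)\rho}\in L^1(\mu)$, and H\"older's inequality then controls $\theta^-$. This proves (3).

For (4), let $\theta_\eps=\frac1{2k}\log(|s|^2+\eps)-\Phi$, let $\chi$ be a compactly supported cutoff, and put $I^2=\int\chi^2|\nabla\theta_\eps|^2e^{\beta\theta_\eps}d\nu$. Since $\Delta\theta_\eps\ge-n$, integration by parts gives
\[
\beta I^2\le n\int\chi^2e^{\beta\theta_\eps}d\nu+2I\Bigl(\int|\nabla\chi|^2e^{\beta\theta_\eps}d\nu\Bigr)^{1/2}.
\]
Let $\eps\to0$. Then let $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$, which completeness permits. We get $\|\nabla\theta\|^2\le n/\beta$. Since $\theta\in L^2(\mu)$ and $\theta s\in W^{1,2}_{\rm loc}$, the proof of \eqref{Hmu} applies to $\theta$ and gives (4).
\end{proof}

In the next proof H\"ormander's estimate controls a second variation, as in B. Berndtsson's curvature computation (\cite{Ber}). Here the parameter is the exponent of integrability.

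\begin{lem}\label{mono}
For all $\beta\ge1$, we have $G(1)\le G(\beta)+n\log(e\beta)$.
\end{lem}

\begin{proof}
Put $H(\beta)=\beta\log\beta-(\beta-1)\log(\beta-1)$. Then $H(1)=0$, $H(\beta)\le\log(e\beta)$ and $H''(\beta)=-1/(\beta(\beta-1))$. We claim that $G_k+nH$ is concave on $[1,k/2]$. Granting this, $G+nH$ is concave on $[1,\infty)$ by Lemma \ref{approx}. By \eqref{low} it is nondecreasing, and the Lemma follows.

Let $1<\beta<k/2$, and take $s,\theta,\mu,h$ as in Lemma \ref{ext}(4). For small $\tau\in\C$, use $s(1-\tau h/p)$ as a competitor for $G_k(\beta+\re\tau)$. With
\[
Y=\theta\re\tau+\Bigl(p+\frac{\re\tau}k\Bigr)\log\Bigl|1-\frac{\tau h}p\Bigr|,
\]
the inequality $\log x\le x-1$ gives
\begin{equation}\label{comp}
G_k(\beta+\re\tau)-G_k(\beta)\le\int(e^Y-1)\,d\mu-\int Y\,d\lambda .
\end{equation}
The terms of order one and two of $Y$ in $\tau$ are
\[
Y_1=\re\bigl(\tau(\theta-h)\bigr),\qquad Y_2=-\frac1{2p}\re(\tau^2h^2)-\frac1\beta\re\tau\,\re(\tau h).
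\]
The remainder $e^Y-1-Y_1-Y_2-\frac12Y_1^2$ is $o(|\tau|^2)$ almost everywhere. It is also bounded by a constant times $|\tau|^2(|h|^2+e^{\eps|\theta|})$. To see this, use Taylor's formula where $|\tau|(|\theta|+|h|)\le p/2$, and use $e^Y\le e^{|\tau\theta|}(1+|\tau h|/p)$ elsewhere. By Lemma \ref{ext}(3), its integral is $o(|\tau|^2)$.

Average \eqref{comp} over $|\tau|=r$. The mean of $Y_1$ is zero. The mean of $Y_2$ is $-r^2\re h/(2\beta)$, and its integrals against $\mu$ and $\lambda$ cancel by Lemma \ref{ext}(1). Therefore
\[
\frac1{2\pi}\int_0^{2\pi}G_k(\beta+r\cos t)\,dt-G_k(\beta)\le\frac{r^2}4\|\theta-h\|^2+o(r^2)\le-\frac{r^2}4nH''(\beta)+o(r^2).
\]
Consequently the sum of $G_k+nH$ and a strictly concave quadratic polynomial has no interior local minimum. Since $G_k+nH$ is lower semicontinuous, it lies above each of its chords.
\end{proof}

\subsection{Peak functions and plurisubharmonic majorants}

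The next Lemma is a psh substitute for the peak sections of \cite{DS}. It requires no lower bound on $V_x$.

\begin{lem}\label{peak}
There is $\beta_0=\beta_0(n)$ such that, for each $x\in D$, some $\pi_x\in\PP$ satisfies $\pi_x(x)=0$ and $\pi_x\le C-d(x,\cdot)/\beta_0$.
\end{lem}

\begin{proof}
Let $a=\kappa+1$, $\beta=\beta_0=1+6a^2$ and $\rho=d(x,\cdot)$, and let $\lambda$ be the Dirac mass at $x$. Choose $k\ge2\beta$ with $G_k(\beta)\le G(\beta)+1$. Let $\theta$ attain $G_k(\beta)$, with $\theta(x)=0$. Put $M=\int e^{\beta\theta}d\nu$ and $\mu=e^{\beta\theta}\nu/M$, and let $R$ be a median of $\rho$ for $\mu$.

We first use the classical concentration argument (cf.\ \cite{GM}). Each of the functions $\chi=\exp(\frac a2\min((\rho-R)^\pm,T))-1$ vanishes on a set of measure at least $1/2$. Lemma \ref{ext}(2) thus gives $\|\chi\|\le a^{-1}\|\nabla\chi\|\le\frac12\|\chi+1\|$. Letting $T\to\infty$, we get
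\begin{equation}\label{conc}
\int e^{a|\rho-R|}d\mu\le8 .
\end{equation}
Since $\theta/2\in\PP$, the Cauchy--Schwarz inequality and (R1) give
\[
\frac Me\le e^{G(\beta)}\le\int e^{\beta\theta/2}d\nu\le(8M)^{1/2}\Bigl(\int e^{-a|\rho-R|}d\nu\Bigr)^{1/2}\le C\bigl(MV_xe^{\kappa R}\bigr)^{1/2}.
\]
So $M\le CV_xe^{\kappa R}$. By (R2), \eqref{conc} and the inequality $V_x\le Ce^{\kappa\rho(y)}V_y$,
\[
e^{\beta\theta(y)}\le\frac{CM}{V_y}\mu(B(y,1))\le C\exp\bigl(\kappa\rho(y)+\kappa R-a|\rho(y)-R|\bigr).
\]
At $y=x$ this reads $1\le Ce^{-R}$. Hence $R\le C$, and $e^{\beta\theta}\le Ce^{-\rho}$.
\end{proof}

Choose a maximal set $\{x_i\}$ of points at mutual distance at least $1/2$, and put $B_i=B(x_i,1)$ and $V_i=\nu(B_i)$. The balls $\frac12B_i$ cover $D$, and the balls $2B_i$ have bounded overlap.

\begin{lem}\label{maj}
If $c_i\ge0$ and $0<\sum c_iV_i<\infty$, there is a function $m>0$ such that $m\ge c_i$ on $B_i$, $\int m\,d\nu\le C\sum c_iV_i$, and $\log m+(1-c)\Phi$ is psh, with $c=c(n)>0$.
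\end{lem}

\begin{proof}
\emph{First step: one ball.} We show that for each $i$ there is $\theta_i\in\PP$ with
\begin{equation}\label{bump}
\theta_i\ge0\text{ on }B_i,\qquad\int e^{\theta_i}d\nu\le CV_i .
\end{equation}
Let $(y_j)$ be dense in $B_i$, and let $\lambda$ be a probability measure carried by $y_1,\dots,y_l$. The competitor $\max_{j\le l}\pi_{y_j}$ and (R1) show that $G((\kappa+1)\beta_0)\le\log(CV_i)$. Lemma \ref{mono} gives $G(1)<\log(C_1V_i)$. Thus some $\theta\in\PP$ satisfies $\int e^\theta d\nu<C_1V_i$ and $\int\theta\,d\lambda>0$. Replacing it by $\log(e^\theta+\eps e^{-\Phi})$, we may suppose that it is finite everywhere.

Consider the vectors of $\mathbb R^l$ that are dominated by $(\theta(y_j))_{j\le l}$ for some $\theta\in\PP$ with $\int e^\theta d\nu\le C_1V_i$. They form a convex set. This set contains $0$, since a separating functional would have nonnegative coefficients and would contradict the preceding paragraph. So one such $\theta$ is nonnegative at $y_1,\dots,y_l$.

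As $l\to\infty$, a subsequence of these functions converges in $L^1_{\rm loc}$ to some $\theta_i\in\PP$, which dominates their upper limit at every point. Upper semicontinuity and Fatou's lemma give \eqref{bump}.

\medskip
\emph{Second step: summation.} We use the iteration of J. L. Rubio de Francia (\cite{RdF}). Given any family satisfying \eqref{bump}, put $(Tc)_i=\sum_jc_j\sup_{B_i}e^{\theta_j}$. By (R2) and bounded overlap, $T$ has norm at most $C_0$ for the norm $\sum|c_i|V_i$. The sequence $a=\sum_{l\ge0}(2C_0)^{-l}T^lc$ satisfies $a\ge c$ and $Ta\le2C_0a$. Therefore $m=\sum a_je^{\theta_j}$ converges normally on each $B_i$, and
\begin{equation}\label{sum}
c_i\le a_i\le m\le2C_0a_i\ \text{ on }B_i,\qquad\int m\,d\nu\le C\sum c_iV_i .
\end{equation}
It follows that $m>0$, $\log m\in\PP$, and $|\log m(y)-\log m(z)|\le C(1+d(y,z))$.

\medskip
\emph{Third step: strict plurisubharmonicity on one ball.} We show that in \eqref{bump} we may also require $\theta_i+(1-c_1)\Phi$ to be psh in $B_i$, with $c_1=c_1(n)>0$. The second step, applied to a sequence with a single nonzero term, gives $\theta$ satisfying \eqref{bump} and $|\theta(y)-\theta(z)|\le C(1+d(y,z))$.

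Choose $R=R(n)>1$ such that $\pi_y\le-2$ outside $B(y,R-1)$ for all $y$. Let
\[
S(t)=-\eps^{-1}\log(1+e^{-\eps t}),\qquad q=1-S'.
\]
Then $S(t)\le t$, $0<q<1$ and $0<q'\le\eps q$. With $q_y=q(\theta(y))$, define
\[
\zeta_y=S(\theta(y))+(1-q_y)(\theta-\theta(y))+\tfrac12q_y\pi_y .
\]
The function $\zeta_y+(1-q_y/2)\Phi$ is psh, and $\zeta_y(y)=S(\theta(y))$. On $B(y,R+1)$ we have $|\theta-\theta(y)|\le C$. So, if $\eps=\eps(n)$ is small, Taylor's formula gives
\[
\zeta_y\le S(\theta)+\tfrac12q_y(1+\pi_y)\quad\text{on }B(y,R+1).
\]
In particular $\zeta_y(z)<\zeta_z(z)$ when $|d(y,z)-R|<1$.

Put $\zeta(z)=\sup\{\zeta_y(z):d(y,z)<R\}$. By the last inequality, on any ball $B(z_0,1/2)$ this is the supremum over the fixed index set $B(z_0,R)$. Hence its upper regularization $\zeta^*$ belongs to $\PP$, and $S(\theta)\le\zeta^*\le\theta+C$. When $z_0\in B_i$, all these indices satisfy $\theta(y)\ge-C$, so $q_y\ge2c_1$. The function $\theta_i=\zeta^*-S(0)$ has the required properties.

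\medskip
To conclude, apply the second step to this improved family. On $B_i$ we have $\log m+\Phi=\log(e^{\psi_1}+e^{\psi_2})$, where $\psi_1=\log a_i+\theta_i+\Phi$, the function $\psi_2$ is psh, and $\psi_2\le\psi_1+C$ by \eqref{sum}. For smooth psh functions,
\[
i\partial\db\log(e^{\psi_1}+e^{\psi_2})\ge(1+e^{\psi_2-\psi_1})^{-1}\,i\partial\db\psi_1 .
\]
Convolution preserves the inequality $\psi_2\le\psi_1+C$. We therefore obtain $i\partial\db(\log m+\Phi)\ge c\,i\partial\db\Phi$ on every $B_i$.
\end{proof}

\subsection{Proof of Theorem \ref{wdbar}}

Give the trivial line bundle $E$ the norm $|a|_E=|a|e^{-\Phi}$, whose curvature is $2g$. The two integrals in the Theorem are then the norms $\|\cdot\|_1$ of $E$-valued forms in $L^1(\nu)$.

Let $\Box=\db\db^*+\db^*\db$, which is essentially self-adjoint by completeness. On $(0,q)$-forms the Weitzenb\"ock formula is
\[
\Box=\nabla^*\nabla+\tfrac12\mathrm{Ric}+2q-n,
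\]
where $\mathrm{Ric}$ acts as a derivation. The term of order zero is at least $-n$. Hence $a_t=e^{-t\Box}a$ satisfies
\begin{equation}\label{kato}
|a_t|_E\le e^{nt}P_t|a|_E,\qquad(\partial_t-\Delta)|a_t|_E^2\le2n|a_t|_E^2-2|\nabla a_t|_E^2 .
\end{equation}
The first inequality is semigroup domination (\cite{HSU}), and it extends $e^{-t\Box}$ to $L^1$. On test forms the semigroup commutes with $\db$ and $\db^*$.

Let $\sigma$ be a test section and $t\le1$. Integrating the second inequality of \eqref{kato} against the square of a cutoff shows that the mean of $|\nabla\sigma_{t'}|_E^2$ over $B(x,\sqrt t)\times\{t/2<t'<t\}$ is at most $C\|\sigma\|_\infty^2/t$. Since $e^{-2nt}|\db\sigma_t|_E^2$ is a subsolution of the heat equation, (R2) gives
\[
\|\db\sigma_t\|_\infty\le Ct^{-1/2}\|\sigma\|_\infty .
\]
By duality, the operator $K=\int_0^1\db^*e^{-t\Box}dt$ extends from $L^1\cap L^2$ to $L^1$, with norm at most $C$.

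For a test $(0,1)$-form $a$ we have
\[
a-a_1=\int_0^1\bigl(\db e^{-t\Box}\db^*a+\db^*e^{-t\Box}\db a\bigr)dt .
\]
Both $e^{-t\Box}\db a$ and its image under $\db^*$ are bounded, by \eqref{kato}. Using cutoffs whose gradients tend uniformly to zero, we see that the closed integrable form $f$ annihilates the second term. Thus
\[
f=\db Kf+f_1,\qquad f_1=e^{-\Box}f .
\]

We may suppose $f_1\ne0$. Put $c_i=\sup_{B_i}|f_1|_E$. By \eqref{kato} and (R5),
\[
\sum c_iV_i\le C\int P_2|f|_E\,d\nu\le C\|f\|_1 .
\]
Take $m$ from Lemma \ref{maj}, and apply \eqref{H} with $\Psi=\log m+\Phi+\varphi$. We get a solution of $\db u_1=f_1$ with
\[
\int\frac{|u_1|_E^2}m\,d\nu\le C\int\frac{|f_1|_E^2}m\,d\nu\le C\int m\,d\nu .
\]
The Cauchy--Schwarz inequality gives $\|u_1\|_1\le C\int m\,d\nu\le C\|f\|_1$, and $u=Kf+u_1$ is the required solution.\qed

\section{Anisotropic estimates of closed positive currents}

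Let $L(s)=\log(A/s)$. We fix one of the following pairs of weights, which correspond to the three cases of Theorem \ref{main}:
\begin{equation}\label{weights}
(w,W)=(1,\ sL^a)\ \text{ with }a>3,\qquad(L^{-3},\ sL^3),\qquad(s^\alpha,\ sL^2).
\end{equation}
The constant $A$ is taken so large that $L\ge1$ and $W$ increases on the range of distances considered. Both weights are nondecreasing and doubling, $W(s)/s$ decreases, and
\begin{equation}\label{hardyw}
\int_0^s\frac{L^2w}W\lesssim w(s).
\end{equation}
In an integral over a domain, $w$, $W$ and $L$ are evaluated at the distance to the boundary of that domain. From now on constants may depend on the domain and on the weights. We write $\Delta_0$ for the Euclidean Laplacian.

In this Section we suppose that $D$ has a continuous function $\Gamma$ such that
\begin{equation}\label{DF}
0<\Gamma\le1,\qquad-\Gamma\text{ is psh},\qquad\Gamma\simeq\delta^\eta\ \text{ for some }\eta\in(0,1].
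\end{equation}
Every bounded pseudoconvex domain with Lipschitz boundary has such a function, by P. S. Harrington's extension (\cite{Har}) of the Diederich--Forn\ae ss theorem.

The functions $3\log(1-\log\Gamma)$ and $-(\alpha/\eta)\log\Gamma$ are continuous and psh. Adding $|z|^2$ and applying Richberg's regularization, we get in each case of \eqref{weights} a smooth psh function $\varphi_0\ge0$ with $e^{-\varphi_0}\simeq w(\delta)$. Let $g$ be the metric associated with $\varphi_0$. By Lemma \ref{KE}(1), $\Lambda\lesssim L(\delta)$.

The $g$-trace of the positive form $i\partial\db v$ is $\Delta v$. The following estimate is our Malliavin condition.

\begin{thm}\label{mall}
Every smooth psh function $v$ in $D$ satisfies
\[
\int_D\frac wW\,\Delta v\,dV\lesssim\int_D\frac{L^2w}W\,|v|\,dV .
\]
Consequently the forms $f_j=\db(\partial v/\partial z_j)$ satisfy
\begin{equation}\label{mixed}
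\int_Dw\,|f_j|_g\,dV\lesssim\Bigl(\int_DwW\Delta_0v\,dV\Bigr)^{1/2}\Bigl(\int_D\frac{L^2w}W|v|\,dV\Bigr)^{1/2}.
\end{equation}
\end{thm}

\begin{proof}
Consider the balls $B=B(x,r)$ with $r=c/\Lambda(x)$. By Lemma \ref{KE}(2), if $c$ is small, $\Phi$ varies by at most $1$ on $16B$. Take a maximal family for which the balls $\frac14B$ are disjoint. Then the balls $B$ cover $D$, and the balls $16B$ have bounded overlap. Since $w\,dV\simeq e^{-\Phi}d\nu$, it suffices to prove
\begin{equation}\label{ball}
\fint_B\frac{\Delta v}W\lesssim\frac1{r^2}\fint_{16B}\frac{|v|}W .
\end{equation}

Let $q=\eta/(1+\eta)$ and $I=(\fint_{16B}|v|^q)^{1/q}$. By (R2), $M=\sup_{8B}v^+\lesssim I$. By (R3),
\[
\fint_{2B}(M-v)\lesssim M+\inf_{2B}|v|\lesssim I .
\]
Hence $\fint_{2B}|v|\lesssim I$, and (R4) gives $\fint_B\Delta v\lesssim r^{-2}I$.

Let $W_0=\inf_{16B}W(\delta)$. On $16B$ we have $W/W_0\le\delta/\inf_{16B}\delta$. As $\Gamma$ is superharmonic for $\Delta$, (R3) and \eqref{DF} give $\fint_{16B}W^\eta\lesssim W_0^\eta$. By H\"older's inequality,
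\[
I\le\Bigl(\fint_{16B}W^\eta\Bigr)^{1/\eta}\fint_{16B}\frac{|v|}W\lesssim W_0\fint_{16B}\frac{|v|}W ,
\]
and \eqref{ball} follows.

Finally, the positivity of $i\partial\db v$ gives $|f_j|_g^2\le v_{j\bar j}\,\Delta v$. The Cauchy--Schwarz inequality then yields \eqref{mixed}.
\end{proof}

\section{Estimates for the $\partial\db$-operator}

Let $\Omega$ be a bounded pseudoconvex domain with Lipschitz boundary. For a domain $D$, let $\mathcal W(D)$ be the space of functions $a\in W^{1,1}_{\rm loc}(D)$ with $\int_Dw\,(|a|+|da|)\,dV<\infty$.

\begin{thm}\label{glob}
If $v$ is psh in $\Omega$ and $\int_\Omega wW\,\Delta_0v<\infty$, there is a holomorphic function $h$ such that $v-2\re h\in\mathcal W(\Omega)$.
\end{thm}

We first prove this locally. We then patch the local solutions with the weights $e^{-t|z|^2}$ of J. J. Kohn (\cite{Koh}). In this Section balls and norms are Euclidean.

\subsection{The local solution}

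Each point of $\overline\Omega$ has arbitrarily small convex neighborhoods $U$ such that $D=\Omega\cap U$ is starshaped with respect to a ball whose closure does not contain the point. At a boundary point, take a thin cylinder in the direction of the Lipschitz graph. The domain $D$ satisfies \eqref{DF}: take the minimum of the function for $\Omega$ and of the concave function $\delta_U^\eta$.

Let the ball be $\{|z|<4r_0\}$. For $z\in D$ and $0\le s\le1$,
\begin{equation}\label{star}
\delta(sz)\ge s\delta(z)+4r_0(1-s).
\end{equation}
Hence $\delta\simeq\ell(\vartheta)-\sigma$ on each ray $\{\sigma\vartheta:0\le\sigma<\ell(\vartheta)\}$ of $D$, where $|\vartheta|=1$. For $\sigma>2r_0$ we have
\begin{equation}\label{ray}
|a(\sigma\vartheta)|\lesssim\int_{r_0}^{2r_0}|a(\tau\vartheta)|\,d\tau+\int_{r_0}^\sigma|da(\tau\vartheta)|\,d\tau .
\end{equation}
With \eqref{hardyw} and Fubini's theorem, this gives
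\begin{equation}\label{hardy}
\int_Dw|a|\lesssim\int_D\frac{L^2w}W|a|\lesssim\int_{|z|<2r_0}|a|+\int_Dw|da| .
\end{equation}
If $a$ has mean zero on $\{|z|<2r_0\}$, the first term on the right can be dropped, by Poincar\'e's inequality.

For $t\ge1$ put $\omega=w(\delta)e^{-t|z|^2}$ and $r(z)=\frac14\min(\delta(z),r_0/t)$. Uniformly in $t$,
\begin{equation}\label{tail}
\int_\sigma^{\ell(\vartheta)}\omega(\tau\vartheta)\,d\tau\lesssim r(\sigma\vartheta)\,\omega(\sigma\vartheta)\qquad(\sigma\ge r_0/2).
\end{equation}

\begin{lem}\label{poinc}
Let $\xi$ be smooth in $D$, and let $b$ be a $(1,0)$-form such that $\partial\xi-b$ is holomorphic. There is a holomorphic function $h$ such that, uniformly in $t$,
\[
\int_{D\cap\{|z|>r_0\}}\omega\,|\partial(\xi-h)|\lesssim\int_D\omega|b| .
\]
For $t=1$ the left integral may be taken over all of $D$.
\end{lem}

\begin{proof}
Put $\gamma=\partial\xi-b=\sum\gamma_jdz_j$. The form $d\gamma=-\partial b$ is holomorphic. The mean value property with a smooth radial kernel gives $|d\gamma(z)|\lesssim r(z)^{-2n-1}\int_{|\zeta-z|<r(z)}|b|$. On such a ball, $r$ and $\omega$ vary by a bounded factor. Therefore
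\[
\int_Dr\omega|d\gamma|\lesssim\int_D\omega|b|,\qquad\sup_{|z|\le r_0/2}|d\gamma|\lesssim t^{2n+1}e^{9tr_0^2/16}\int_D\omega|b| .
\]
Let $h(z)=\int_0^1\sum z_j\gamma_j(sz)\,ds$. The homotopy formula gives
\[
|\gamma-dh|(\sigma\vartheta)\lesssim\int_0^\sigma|d\gamma(\tau\vartheta)|\,d\tau .
\]
Integrate this against $\omega$ over $\{|z|>r_0\}$. The part $\tau\ge r_0/2$ is controlled by \eqref{tail} and the first bound. The part $\tau<r_0/2$ is controlled by the second bound, because $\int_{|z|>r_0}\omega\lesssim e^{-tr_0^2}$. For $t=1$ the same argument applies on $D$. Since $\partial(\xi-h)=b+\gamma-dh$, the Lemma follows.
\end{proof}

\begin{lem}\label{loc}
Theorem \ref{glob} holds for the domain $D$.
\end{lem}

\begin{proof}
Put $\mathcal B(v)=\int_DwW\Delta_0v$. Suppose first that $v$ is smooth near $\overline D$. Then
\[
\mathcal E=\inf\Bigl\{\int_Dw\,|d(v-2\re h)|:h\text{ holomorphic in }D\Bigr\}
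\]
is finite. We claim that $\mathcal E\lesssim\mathcal B(v)$.

We may suppose that $\mathcal E>0$. Choose $v'=v-2\re h$, of mean zero on $\{|z|<2r_0\}$, with $\int w|dv'|\le2\mathcal E$. By Theorem \ref{wdbar}, \eqref{mixed} and \eqref{hardy}, the equations $\db b_j=\db(\partial v'/\partial z_j)$ have solutions with
\[
\int_Dw|b_j|\lesssim(\mathcal B(v)\mathcal E)^{1/2}.
\]
Lemma \ref{poinc}, with $t=1$, $\xi=v'$ and $b=\sum b_jdz_j$, gives $\mathcal E\lesssim(\mathcal B(v)\mathcal E)^{1/2}$. This proves the claim.

In general, let $v_\eps(z)$ be the average of $v((1-\eps)z+\eps y)$ against a fixed smooth probability density supported in $\{|y|<r_0\}$. By \eqref{star}, $v_\eps$ is smooth and psh near $\overline D$, and $\mathcal B(v_\eps)\lesssim\mathcal B(v)$. The claim and \eqref{hardy} give holomorphic functions $h_\eps$ such that $v_\eps-2\re h_\eps$ is bounded in $\mathcal W(D)$. Since $v_\eps\to v$ in $W^{1,1}_{\rm loc}$, the $h_\eps$ form a normal family once $\im h_\eps(0)=0$. Fatou's lemma finishes the proof.
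\end{proof}

\subsection{The global solution}

Cover $\overline\Omega$ by finitely many sets $U_i$ as above, with $D_i=\Omega\cap U_i$ starshaped with respect to $\{|z-p_i|<4r_i\}$. We choose them so that there are $\chi_i\in\mathcal C_c^\infty(U_i\cap\{|z-p_i|>3r_i\})$ with $\sum\chi_i=1$ near $\overline\Omega$. We have $\delta_{D_i}\le\delta_\Omega$, and the two distances are comparable on $\Omega\cap\operatorname{supp}\chi_i$.

For a function or a $(0,1)$-form $a$, put
\[
\|a\|_t=\int_\Omega\bigl(t|a|+|\partial a|\bigr)\,w\,e^{-t|z|^2}dV\qquad(t\ge1).
\]
Whether this norm is finite does not depend on $t$.

\begin{lem}\label{patch}
If $f$ is a smooth $\db$-closed $(0,1)$-form in $\Omega$ with $\|f\|_t<\infty$, then $\db u=f$ has a solution in $\mathcal W(\Omega)$.
\end{lem}

\begin{proof}
We first find solutions $u_i$ in $D_i$ such that, uniformly in $t$,
\begin{equation}\label{gain}
\int_{\Omega\cap\operatorname{supp}\chi_i}\bigl(t|u_i|+|\partial u_i|\bigr)w(\delta_\Omega)\,e^{-t|z|^2}dV\lesssim t^{-1/2}\|f\|_t .
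\end{equation}
Multiplication by $\exp t(|p_i|^2-2\bar p_i\cdot z)$ changes the Gaussian into $e^{-t|z-p_i|^2}$. It changes the norms by a bounded factor, because its logarithmic derivative is $O(t)$. So we may suppose that $p_i=0$ and use the notation of the preceding subsection.

Let $\xi$ be any solution of $\db\xi=f$ in $D_i$. Apply Theorem \ref{wdbar} and Lemma \ref{KE}(3) in $D_i$, with $\varphi=\varphi_0+t|z|^2$. We can solve $\db b_j=\partial f/\partial z_j$ with $\int\omega|b_j|\lesssim t^{-1/2}\|f\|_t$. Lemma \ref{poinc} gives $u_i=\xi-h$ with
\[
I:=\int_{|z|>r_0}\omega|du_i|\lesssim t^{-1/2}\|f\|_t .
\]
Add a constant so that $u_i$ has mean zero on the shell $\{r_0<|z|<2r_0\}$. Its $L^1$ norm on this shell is then $O(e^{4tr_0^2}I)$. By \eqref{ray} and \eqref{tail},
\[
t\int_{|z|>3r_0}\omega|u_i|\lesssim te^{-5tr_0^2}I+I\lesssim I ,
\]
which proves \eqref{gain}.

Put $u'=\sum\chi_iu_i$ and $f'=f-\db u'=-\sum u_i\db\chi_i$. The form $f'$ is smooth and closed, and \eqref{gain} gives $\|u'\|_t+\|f'\|_t\le\frac12\|f\|_t$ for $t$ large. Iterating and summing, we obtain a solution $u$ with $\|u\|_t\le\|f\|_t$. Since $\db u=f$, it belongs to $\mathcal W(\Omega)$.
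\end{proof}

\begin{proof}[Proof of Theorem \ref{glob}]
By Lemma \ref{loc}, $v=v_i+2\re h_i$ in $D_i$, with $h_i$ holomorphic and $v_i\in\mathcal W(D_i)$. Near each point of $\overline\Omega\cap U_i\cap U_j$, the form $d(h_i-h_j)=\partial(v_j-v_i)$ is integrable against $w(\delta_\Omega)$. So is $h_i-h_j$, by \eqref{hardy} applied in a smaller starshaped piece.

Let $\xi=\sum\chi_ih_i$. Then
\[
f=\db\xi=\sum_{i,j}\chi_j(h_i-h_j)\,\db\chi_i
\]
satisfies $\|f\|_t<\infty$. Take $u$ from Lemma \ref{patch}. The function $h=\xi-u$ is holomorphic, and
\[
v-2\re h=\sum\chi_iv_i+2\re u\in\mathcal W(\Omega).\qedhere
\]
\end{proof}

\section{Zero sets of the functions of the Nevanlinna classes}

We now prove Theorem \ref{main}. Let $F_0$ define $X$, and put $v=\log|F_0|$. By the Poincar\'e--Lelong formula, $\Delta_0v$ is a constant multiple of the area measure of $X$. For the three pairs \eqref{weights}, the products $wW$ are $\delta L^a$, $\delta$ and $\delta^{1+\alpha}L^2$. In each case the hypothesis on $X$ is therefore that of Theorem \ref{glob}. We obtain a function $F=F_0e^{-2h}$ which defines $X$ and satisfies $\log|F|\in\mathcal W(\Omega)$.

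Apply \eqref{ray} to $a=\log|F|$ in each $D_i$. On a ray, the points of $\operatorname{supp}\chi_i$ with $\eps<\delta_\Omega<2\eps$ form a set of length $O(\eps)$. At the points of the ray that precede them, $w(\delta)\gtrsim w(\eps)$. Consequently
\[
w(\eps)\,T_F(\eps)\lesssim\int_\Omega w\,(|a|+|da|)\,dV<\infty .
\]
This proves (1) and (2). In case (3) we have $L^2w/W=\delta^{\alpha-1}$, and \eqref{hardy} in each $D_i$ shows that $F\in N_\alpha(\Omega)$.\qed

\section{Remarks}\label{rem}

\subsection{A logarithm is necessary in Theorem \ref{glob}}

Let $\alpha>0$ and $0\le a<1$, and consider the domain of finite type
\[
\Omega=\{|z_3|^2+P<1\}\subset\C^3,\qquad P=|z_1|^8+|z_1z_2^2|^2+|z_2|^8 .
\]
We construct a smooth psh function $v$ with $\int\delta^{1+\alpha}L^a\Delta_0v<\infty$ such that $\delta^{\alpha-1}(v-2\re h)$ is not integrable for any holomorphic $h$. The best power of $L$ in the third pair \eqref{weights} thus lies between $1$ and $2$.

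Let $\chi$ be smooth, equal to $0$ on $(-\infty,-\frac{11}{64}]$ and to $1$ on $[-\frac9{64},\infty)$. For $k=2^{2^j}$, $j\ge2$, put
\[
v_k=\chi\Bigl(\frac{\log|z_2|}{\log k}\Bigr)\re(z_2^2z_3^k)+\frac M{\log k}\,|z_2|^2\bigl(|z_3|^k+|z_3|^{k/2}\bigr).
\]
In the coordinates $(\log z_2,k\log z_3)$, the complex Hessian of the first term is $O(|z_2^2z_3^k|/\log k)$. So $v_k$ is psh in $\Omega$ for a large fixed $M$.

We have $\Delta_0v_k\lesssim(1+k^2|z_2|^2)|z_3|^{k/2-2}/\log k$ and $\int_{\C^2}|z_2|^2e^{-kP/8}\lesssim k^{-1}\log k$. Integrating first in $z_3$, we get
\[
\int_\Omega\delta^{1+\alpha}L^a\Delta_0v_k\lesssim k^{-\alpha-1}(\log k)^a .
\]
Hence $v=\sum c_kv_k$, with $c_k=k^{\alpha+1}(\log k)^{-(1+a)/2}$, has finite weighted mass. The series converges smoothly on compact sets.

As in \cite{Du}, one Fourier coefficient gives the obstruction. Under the torus action, the component of $v-2\re h$ of frequency $(0,2,k)$ is $(c_k\chi/2-b_k)z_2^2z_3^k$, with $b_k$ constant. The first factor has modulus at least $c_k/4$ on one of the annuli
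\[
k^{-12/64}<|z_2|<k^{-11/64},\qquad k^{-9/64}<|z_2|<k^{-8/64}.
\]
On both, $P\le3/k$ when $|z_1|<k^{-1/2}|z_2|^{-2}$. Therefore
\[
\int_\Omega\delta^{\alpha-1}|v-2\re h|\gtrsim c_kk^{-\alpha-1}\log k=(\log k)^{(1-a)/2}\longrightarrow\infty .
\]

\subsection{The supercanonical volume form}

Let $D$ be any bounded pseudoconvex domain, and take $\varphi=0$. The zero-order Bergman kernel of \cite{CYa} is
\[
K_0(x)=\sup\Bigl\{e^{\psi(x)}:\psi\text{ psh},\ \int_De^\psi dV\le1\Bigr\}=e^{\Phi(x)-G(1)},
\]
where $\lambda$ is the Dirac mass at $x$. Let $Q$ be the pluriharmonic part of the second order Taylor polynomial of $\Phi$ at $x$. For small $\eps$, the function $\theta$ equal to $\max(Q-\Phi,-\eps\Lambda)$ near $x$ and to $-\eps\Lambda$ elsewhere belongs to $\PP$. It satisfies $\theta(x)=0$ and $\int e^{\beta\theta}d\nu\sim(\pi/\beta)^n$ as $\beta\to\infty$. Lemma \ref{mono} therefore gives
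\[
K_0\ge(\pi e)^{-n}\det(g_{j\bar k}).
\]
For the ball, the ratio $K_0/\det(g_{j\bar k})$ is $n!\,\pi^{-n}(n+1)^{-n}$. So $\pi e$ cannot be replaced by a smaller constant independent of $n$.

\end{document}
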